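\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\ddc}{dd^c}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\EE}{\mathrm{E}}
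\newcommand{\II}{\mathrm{I}}
\newcommand{\JJ}{\mathrm{J}}
\newcommand{\MM}{\mathrm{M}}
\newcommand{\NN}{\mathrm{N}}
\newcommand{\RR}{\mathrm{R}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\LAut}{LAut}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\title[The YTD Conjecture for log terminal K\"ahler spaces]{The transcendental Yau-Tian-Donaldson Conjecture for log terminal K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

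\begin{document}

\begin{abstract}
We show that a K\"ahler class on a compact K\"ahler space with log terminal singularities contains a singular cscK metric, or more generally a singular weighted cscK metric, if and only if it is uniformly $K$-stable relative to a maximal torus. Nothing is assumed about projectivity, the automorphism group, the existence of a special resolution, or log-concavity of the weight. The main step is the equality between the coercivity threshold of the Mabuchi functional and the stability threshold computed on K\"ahler test configurations.
\end{abstract}

\maketitle

\section{Introduction}
We prove the uniform Yau-Tian-Donaldson Conjecture in the following generality.

\begin{mainthm}[The Yau-Tian-Donaldson Conjecture for log terminal K\"ahler spaces]\label{thmA}
Let $\alpha$ be a K\"ahler class on a compact K\"ahler space $X$ with log terminal singularities, let $T\subset\LAut(X)$ be a maximal compact torus, and let $v>0$ and $w$ be smooth functions on the moment polytope. The following are equivalent:
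\begin{itemize}
\item[i)] $\alpha$ contains a singular $(v,w)$-cscK metric;
\item[ii)] the weighted Mabuchi functional is coercive modulo $T_\C$;
\item[iii)] $(X,\alpha)$ is $T_\C$-uniformly $(v,w)$-weighted $K$-stable.
\end{itemize}
\end{mainthm}

The metrics in $(i)$ are $T$-invariant, have bounded potentials, are smooth on $X_\reg$, and satisfy the growth conditions of Definition \ref{def:cscK}. On a manifold they are smooth. The choice $v=1$ with $w$ constant (resp.\ affine) gives cscK (resp.\ extremal) metrics. Condition $(iii)$ is a lower bound for the weighted Donaldson-Futaki invariants of K\"ahler test configurations.

For smooth $X$, trivial $\LAut(X)$ and constant weights, Theorem \ref{thmA} is the main theorem of Trusiani's paper \cite{Tru26b}, which builds on \cite{DR17,Sjo18,MPWN25} and proposes automorphisms, weights and singularities as further problems. For polarized manifolds it is proved in \cite{Tru26a} when $v$ is log-concave (see also \cite{BJ25,DZ25}), and Jubert-Pan \cite{JP26} removed log-concavity from the estimates on manifolds. For polarized log terminal varieties, $(ii)\Leftrightarrow(iii)$ appears in the appendix of \cite{FHX26}, following \cite{HL25}. Versions of $(ii)\Rightarrow(i)$ were obtained on spaces with a smoothing or a resolution of Fano type \cite{PTT23,BJT26,PT26}, and by Liu \cite{Liu26} for cscK metrics on polarized log terminal varieties. The principal new implication here is $(iii)\Rightarrow(ii)$ for transcendental classes on singular spaces.

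\subsection*{Thresholds and minimizers}
Theorem \ref{thmA} follows from the next two results, in which $X$ is as above and $T\subset\LAut(X)$ is any compact torus. We write $\MM$ for the weighted Mabuchi functional and $\JJ_T$ for the reduced $J$-functional.

\begin{mainthm}[Equality of thresholds]\label{thmB}
If the weighted Futaki invariant vanishes, then the numbers
\begin{align*}
\sigma(X,\alpha)&:=\sup\{\sigma\in\R\,:\,\MM-\sigma\JJ_T\text{ is bounded below}\},\\
\sigma^\NA(X,\alpha)&:=\sup\{\sigma\in\R\,:\,\MM^\NA\geq\sigma\JJ_T^\NA\text{ for all K\"ahler test configurations}\}
\end{align*}
are equal.
\end{mainthm}

\begin{mainthm}[Minimizers]\label{thmC}
The minimizers of $\MM$ among $T$-invariant potentials of finite energy are exactly the potentials of the singular $(v,w)$-cscK metrics. If $T$ is maximal, any two such metrics differ by an element of $T_\C$.
\end{mainthm}

\subsection*{On the proofs of Theorems \ref{thmB}, \ref{thmC}}
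The proof in \cite{Tru26b} passes through stability for models and the Non-Archimedean Calabi-Yau Theorem of \cite{MPWN25}, which is proved for manifolds and without weights. We do not use Non-Archimedean pluripotential theory. As in \cite{BBJ21,Li22}, we start from the multiplier ideals of a destabilizing ray. To their divisor we add a small multiple of the log discrepancy divisor, an idea of Darvas-Zhang \cite{DZ25}. Concavity of the weighted energy then compares the entropy of the ray directly with that of a K\"ahler test configuration approximating this divisor (Proposition \ref{prop:Approx}).

The test configuration is provided by Theorem \ref{thm:Special}, a version over a singular base of the Special Fujita Approximations of \cite{Tru26a,Tru26b}. As there, we use a discrepancy bound for normalized blow-ups and Tosatti's orthogonality theorem \cite{Tos26}. Applying \cite{Tru26b} on a resolution $Y$ of $X$ is not enough: the non-K\"ahler locus has horizontal components, and the resulting classes need not descend to $X$. We remove the horizontal part by truncating the ideals, and we descend to $X\times\P^1$ by a relative vanishing theorem.

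For Theorem \ref{thmC} we solve on $Y$ a weighted form of the regularized system of Liu \cite{Liu26}, who also uses a fixed point theorem. The a priori estimates are those of Chen-Cheng \cite{CC21}, adapted to singularities and weights (compare \cite{PTT23,PT26,JP26,Liu26}). The regularized functional is convex up to a small error, and this supplies the entropy bound needed for a Leray-Schauder argument. The scheme leading from minimizers to coercivity is that of \cite{DaR17,BDL20}.

\subsection*{Future developments}
We do not treat pairs $(X,\Delta)$. We also do not know whether the growth conditions in Definition \ref{def:cscK} hold for every solution on $X_\reg$ with bounded potential.

\subsection*{Structure of the paper}
Section \ref{sec:2} fixes the notation and states the results we quote. Section \ref{sec:3} constructs destabilizing rays, and Section \ref{sec:4} constructs Special Approximations. Theorems \ref{thmB}, \ref{thmC} and \ref{thmA} are proved in Sections \ref{sec:5}, \ref{sec:6} and \ref{sec:7}.

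\section{Preliminaries}\label{sec:2}
Let $X$ be a connected compact K\"ahler space of dimension $n$ with log terminal singularities, $\om\in\alpha$ a K\"ahler form, and $V:=\alpha^n$. Closed $(1,1)$-forms on $X$ are assumed to have smooth local potentials, and $\ddc=\frac{i}{2\pi}\partial\bar\partial$. We usually omit pullbacks from the notation.

\subsection{The resolution}
Let $Y\to X$ be a functorial projective resolution such that the preimage $H=\sum H_i$ of the singular locus is an snc divisor. We identify $X_\reg$ with $Y\setminus H$. Each $H_i$ is exceptional, so $\alpha^{n-1}\cdot H_i=0$. The group $\LAut(X)$ is the identity component of the kernel of the action of $\mathrm{Aut}_0(X)$ on $\mathrm{Alb}(Y)$. We fix a compact torus $T\subset\LAut(X)$ with Lie algebra $\ft$. Functions, forms and metrics on $X$ and $Y$ are $T$-invariant.

Let $\mu$ be the adapted measure of a smooth metric on $K_X$, and $\rho:=\Ric(\mu)$, a smooth form on $X$. There are defining sections $s_i$ of $H_i$ with $|s_i|\leq1$, numbers $c_i>0$ and $a_i>-1$, a K\"ahler form $\om_Y$ and a smooth volume form $dV$ on $Y$ such that
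\begin{equation}\label{eqn:Resolution}
\mu=\prod|s_i|^{2a_i}dV,\qquad \om+\ddc\psi=\om_Y\ \text{ on }Y\setminus H,\qquad\text{where }\psi:=\sum c_i\log|s_i|^2-1 .
\end{equation}
In particular $\mu/dV\in L^p$ for some $p>1$. We denote by $\Theta_i$ the curvature of $\cO(H_i)$.

\subsection{Weighted Monge-Amp\`ere operators}
We follow \cite{Lah19} and \cite[Sec.~3]{BJT26}. For $\xi\in\ft$ let $\hat\xi$ be the vector field with $\hat\xi f=d^cf(\xi)$. An \emph{equivariant form} is a closed $(1,1)$-form $\eta$ with a moment map $m_\eta$, so that $i_\xi\eta=-dm_\eta^\xi$ and $\mathcal L_{\hat\xi}\eta=\ddc m^\xi_\eta$. The forms $\ddc f$ and $\Ric(\mu)$ carry the moment maps $\hat\xi f$ and $-\mathcal L_{\hat\xi}\mu/\mu$. We fix $m_\om$; by \eqref{eqn:Resolution} this also fixes $m_{\om_Y}$. For $u$ in the space $\cH$ of K\"ahler potentials, the moment map $m_u$ of $\om_u:=\om+\ddc u$ takes values in the moment polytope $m_\om(X)$. For $g\in C^\infty(\ft^\vee)$ set
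$$
\MA_g(u):=g(m_u)\,\om_u^n,\qquad \MA^\eta_g(u):=n\,g(m_u)\,\eta\wedge\om_u^{n-1}+\langle g'(m_u),m_\eta\rangle\,\om_u^n .
$$
The total masses are independent of $u$. These operators are the derivatives of functionals $\EE_g$ and $\EE_g^\eta$ vanishing at $0$, and we put $\EE:=\EE_1$.

We regard a path $(u_t)$ as a function $U$ of $(x,\tau)$, where $t=-\log|\tau|^2$. With $\Om:=\om+\ddc U$, fibre integration gives
\begin{equation}\label{eqn:Fibre}
\ddc_\tau\EE_g(u_t)=\int_X g(m_\Om)\frac{\Om^{n+1}}{n+1},\qquad
\ddc_\tau\EE^\eta_g(u_t)=\int_X \Big(g(m_\Om)\,\eta\wedge\Om^n+\langle g'(m_\Om),m_\eta\rangle\frac{\Om^{n+1}}{n+1}\Big).
\end{equation}
These formulas hold for smooth paths and, by regularization, for bounded psh paths.

We extend $v$ and $w$ to $\ft^\vee$ with $v>0$, and scale $v$ so that $\MA_v(u)$ has mass $1$. Put
$$
\tr_{u,v}\eta:=\frac{\MA_v^\eta(u)}{\MA_v(u)},\qquad L_uf:=\tr_{u,v}\ddc f,\qquad S_v(u):=\tr_{u,v}\Ric(\MA_v(u)).
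$$
The operator $L_u=\Delta_{\om_u}+\langle d\log v(m_u),d\,\cdot\,\rangle_{\om_u}$ is symmetric with respect to $\MA_v(u)$.

\subsection{Potentials of finite energy}
Let $(\cE,d_1)$ be the complete metric space of invariant $\om$-psh functions of finite energy, on $X$ or equivalently on $Y$. It contains $\cH$ as a dense subset \cite[Thm.~5.5]{CCh24}. Two of its points are joined by a psh geodesic that depends continuously on them, and a psh path is a geodesic exactly when $\EE$ is affine along it. Set
$$
\JJ(u):=V^{-1}\Big(\int u\,\om^n-\EE(u)\Big),\qquad \Ent(u):=\int\log\frac{\MA_v(u)}{\mu}\,\MA_v(u).
$$

\begin{prop}[{\cite{BBEGZ19}, \cite[Sec.~1, 3]{BJT26}}]\label{prop:E1}
Let $\eta$ be an equivariant form on $X$.
\begin{itemize}
\item[i)] $\MA_g,\MA_g^\eta,\EE_g,\EE_g^\eta$ extend continuously to $\cE$. The operators remain local, and remain the derivatives of the functionals along segments. Moreover $\MA_v(u)$ is comparable to $\om_u^n$, and $|\MA_g(u)|+|\MA^\eta_g(u)|\leq C(\om+\om_u)^n$.
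\item[ii)] $d_1(u,u')$ is comparable to $\int|u-u'|(\MA_v(u)+\MA_v(u'))$, and
\begin{equation}\label{eqn:Concave}
\int(u'-u)\MA_v(u')\leq\EE_v(u')-\EE_v(u)\leq\int(u'-u)\MA_v(u).
\end{equation}
The quantity $\II(u,u'):=\int(u-u')(\om_{u'}^n-\om_u^n)$ satisfies a quasi-triangle inequality and defines the topology of $\{u\in\cE:\sup u=0\}$.
\item[iii)] If $\Phi$ is one of $\EE_g,\EE_g^\eta,\JJ$, and $u,u'$ lie in the ball of radius $R\geq1$ about $0$, then
\begin{equation}\label{eqn:Holder}
|\Phi(u)-\Phi(u')|\leq CR\,\big(d_1(u,u')/R\big)^{2^{-n}} .
\end{equation}
\item[iv)] $\Ent$ is lower semicontinuous and bounded below, and the sets $\{|\sup u|\leq C,\ \Ent(u)\leq C\}$ are compact. Elements of $\cE$ have zero Lelong numbers on $Y$.
\end{itemize}
Statements $(i)$--$(iii)$ also hold for the forms $\om+\e\om_Y$, $0<\e\leq1$, with uniform constants.
\end{prop}

We will often use Jensen's inequality in the form
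\begin{equation}\label{eqn:Jensen}
\int h\,\MA_v(u)\leq\Ent(u)+\log\int e^h\mu .
\end{equation}

If $\gamma_s$ is the flow of $\hat\xi$, put $\xi\cdot u:=\gamma_1^*u+\int_0^1\gamma_s^*m_\om^\xi\,ds$. This lifts the action of $T_\C$ to an isometric, order preserving action on $\cE$. One has $|\xi\cdot u-u|\leq C|\xi|$, and $\EE(\xi\cdot u)-\EE(u)$ is independent of $u$. Define $\JJ_T(u):=\inf_\xi\JJ(\xi\cdot u)$. The function $\xi\mapsto\JJ(\xi\cdot0)$ is convex and vanishes only at $0$, so it grows linearly. On the ball of radius $R$ the infimum can therefore be restricted to $|\xi|\leq CR$, and \eqref{eqn:Holder} holds for $\JJ_T$ too.

\subsection{The Mabuchi functional and singular cscK metrics}
The weighted Mabuchi functional on $\cE$ is
$$
\MM:=\Ent+\RR,\qquad \RR:=\EE_{vw}-\EE_v^\rho .
$$
Its derivative is $(w(m_u)-S_v(u))\MA_v(u)$. One has $\MM(\xi\cdot u+c)=\MM(u)+\Fut(\xi,c)$, where the linear form $\Fut$ on $\ft\oplus\R$ is the \emph{weighted Futaki invariant}. It vanishes if $\MM$ is bounded below. We call $\MM$ \emph{coercive modulo $T_\C$} if $\MM\geq\sigma\JJ_T-C$ for some $\sigma>0$.

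\begin{defi}\label{def:cscK}
A \emph{singular $(v,w)$-cscK metric} is a current $\om_\f$, with $\f\in\cE$ bounded, which on $X_\reg$ is a smooth K\"ahler form satisfying $S_v(\f)=w(m_\f)$ and, for some $C>0$,
$$
C^{-1}\mu\leq\om_\f^n\leq C\mu,\qquad \om_\f\leq Ce^{-C\psi}\om_Y .
$$
\end{defi}
The last inequality says that $\om_\f$ grows at most polynomially near the singular locus. We need the following convexity theorem on $Y$.

\begin{thm}[\cite{BB17,Lah23}]\label{thm:BB}
Let $\theta$ be an equivariant K\"ahler form on $Y$, $\mu'$ a smooth volume form, $\eta\leq\Ric(\mu')$ an equivariant form, and $g\in C^\infty(\ft^\vee)$. Then the functional
$$
K(u):=\int\log\frac{\MA_v(u)}{\mu'}\MA_v(u)-\EE_v^\eta(u)+\EE_g(u),
$$
computed with respect to $\theta$, is convex along the geodesic joining two smooth K\"ahler potentials $u_0,u_1$. Moreover $K(u_1)-K(u_0)\geq\int\dot u_0\,K'(u_0)$, where $\inf(u_1-u_0)\leq\dot u_0\leq u_1-u_0$.
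\end{thm}
The references treat $\eta=\Ric(\mu')$. The general case follows because, by \eqref{eqn:Fibre}, $\EE_v^{\eta'}$ is convex along geodesics when $\eta'\geq0$.

\subsection{Big classes and orthogonality}
A quasi-psh function has \emph{singularities of type $(\cI,c)$} if it is locally $c\log\sum|f_j|^2+O(1)$ for generators $f_j$ of $\cI$. We write $\cJ(\phi)$ for the ideal of germs $f$ with $|f|^2e^{-\phi}$ locally integrable. By the Ohsawa-Takegoshi Theorem, a function of type $(\cJ(\phi),1)$ is less singular than $\phi$. If $\gamma$ is a big class and $\Sigma$ is a prime divisor on a modification, $\nu_\Sigma(\gamma)$ denotes the least generic Lelong number along $\Sigma$ of a positive current in $\gamma$. It is convex and homogeneous in $\gamma$.

\begin{prop}\label{prop:Big}
Let $(Z,\kappa)$ be a compact K\"ahler manifold of dimension $N$, and $\gamma$ a closed $(1,1)$-form whose class, also denoted by $\gamma$, is big.
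\begin{itemize}
\item[i)] There is $C_0>0$ such that, for all $a>0$, $b\in\R$ and every $(a\gamma+b\kappa)$-psh function $\phi$, some $(a\gamma+(b+C_0)\kappa)$-psh function has singularities of type $(\cJ(\phi),1)$.
\item[ii)] For some $s_0,c>0$ there is a $(\gamma-s_0\kappa)$-psh function of type $(\fb,c)$, where the zero set of $\fb$ is the non-K\"ahler locus $\mathrm E_{\mathrm{nK}}(\gamma)$.
\item[iii)] Let $\beta_m$ be nef classes on K\"ahler modifications of $Z$ on which $\fb$ becomes $\cO(-E_m)$. If $\gamma-\beta_m$ is the class of an effective $\R$-divisor and $\beta_m^N\to\Vol(\gamma)$, then $\beta_m^{N-1}\cdot E_m\to0$.
\end{itemize}
\end{prop}
Part $(i)$ is Demailly's regularization with Popovici's uniform constant \cite[Lem.~4.3]{Tru26b}, and $(ii)$ is \cite[Thm.~3.17]{Bou04}. For $(iii)$, the divisor $E$ of $\fb$ on a fixed log resolution $p$ lies in $\mathrm E_{\mathrm{nK}}(p^*\gamma)$ \cite[Prop.~2.5]{Tos18}. The limit in question is $\langle(p^*\gamma)^{N-1}\rangle\cdot E$ by \cite[Lem.~3.5]{Tru26b}. This product vanishes for every divisor in the non-K\"ahler locus by \cite[Cor.~1.2, 1.3]{Tos26}.

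\subsection{Uniform weighted $K$-stability}\label{ssec:K}
A \emph{K\"ahler test configuration} $(\cX,\cA+\cD)$ consists of a normal space $\cX$ with a $T\times\C^*$-equivariant projective modification $\cX\to X\times\P^1$, which is an isomorphism over $\P^1\setminus\{0\}$, and of a K\"ahler class $\cA+\cD$. Here $\cA$ is the pullback of $\alpha$, and $\cD$ is an $\R$-Cartier divisor that is \emph{vertical}, i.e.\ supported on $\cX_0$.

An \emph{snc model} is a smooth equivariant projective modification $\cY$ of $Y\times\P^1$, an isomorphism over $\P^1\setminus\{0\}$, such that $\cY_0+\sum\widetilde H_i$ has snc support, where $\widetilde H_i$ is the strict transform of $H_i\times\P^1$. Finitely many test configurations and snc models are always dominated by an snc model. The \emph{log discrepancy divisor} of $\cY$ is the vertical $\Q$-divisor
$$
\cK_\cY:=K_{\cY/X\times\P^1}-\sum a_i\widetilde H_i+\cY_{0,\red}-\cY_0 .
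$$
If $\cY'$ dominates $\cY$ and $\Sigma$ is a component of $\cY'_0$, then
\begin{equation}\label{eqn:Difference}
\ord_\Sigma(\cK_{\cY'}-\cK_\cY)=1+\ord_\Sigma K_{\cY'/\cY}-\ord_\Sigma\cY_{0,\red}+\sum a_i\ord_\Sigma\widetilde H_i\geq0,
\end{equation}
because reduced snc pairs are log canonical and $a_i>-1$. As $\cK_{Y\times\P^1}=0$, every $\cK_\cY$ is effective.

A \emph{Green function} of an invariant divisor $D$ is a $T\times S^1$-invariant function $g_D=-\log|s_D|^2$, for a smooth metric; the notion extends linearly to $\R$-divisors. An invariant K\"ahler form $\Om\in\cA+\cD$ equals $\om+\ddc g_\cD$ away from $\cX_0$ for some Green function $g_\cD$. The slices $\f_t\in\cH$ of $g_\cD$ form the \emph{ray} of the test configuration. The moment map of $\om+\ddc g_\cD$ extends smoothly across the central fibre. On an snc model $\cY$ dominating $\cX$, and for a vertical divisor $D$, set
\begin{gather*}
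(\Om^n\cdot D)_v:=\int_Dv(m_\Om)\,\Om^n,\qquad \Ent^\NA:=(\Om^n\cdot\cK_\cY)_v,\qquad \MM^\NA:=\Ent^\NA+\RR^\NA,\\
\RR^\NA:=\int_\cY\big((vw)(m_\Om)-\langle v'(m_\Om),m_\rho\rangle\big)\frac{\Om^{n+1}}{n+1}-\int_\cY v(m_\Om)\,\rho\wedge\Om^n .
\end{gather*}
These are equivariant intersection numbers, independent of the choices of $\Om$ and $\cY$ (cf.\ \cite{Lah19}). Following \cite{His16}, put
$$
\JJ^\NA_T:=\inf_{\xi\in\ft}\JJ^\NA_\xi,\qquad \JJ^\NA_\xi:=\lim_{t\to\infty}t^{-1}\JJ(t\xi\cdot\f_t).
$$
The limit exists because both terms of $\JJ$ are convex along psh paths. For rational $\xi$ it is the usual $\JJ^\NA$ of the test configuration twisted by $\xi$.

\begin{defi}
$(X,\alpha)$ is \emph{$T_\C$-uniformly $(v,w)$-weighted $K$-stable} if $\Fut=0$ and there is $\sigma>0$ such that $\MM^\NA\geq\sigma\JJ_T^\NA$ for all K\"ahler test configurations.
\end{defi}
The Donaldson-Futaki invariant is $\DF=\MM^\NA+(\Om^n\cdot(\cY_0-\cY_{0,\red}))_v\geq\MM^\NA$. As in \cite{BHJ17}, it defines the same threshold: a suitable normalized base change multiplies $\MM^\NA$ and $\JJ^\NA_T$ by its degree and makes $\DF$ equal to $\MM^\NA$.

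\section{Convexity and destabilizing rays}\label{sec:3}

\subsection{Regularization on the resolution}
For $0<\e\leq1$ set
$$
\theta_\e:=\om+\e\om_Y,\qquad\mu_\e:=\prod(|s_i|^2+\e)^{a_i}dV,\qquad\Xi_\e:=\Ric(\mu_\e)-\rho .
$$
The densities $\mu_\e/dV$ converge to $\mu/dV$ in $L^p$ for some $p>1$. An index $\e$ means that $(\om,\mu)$ is replaced by $(\theta_\e,\mu_\e)$, while $\rho$ is kept. Thus $\MM_\e=\Ent_\e+\EE_{vw,\e}-\EE^\rho_{v,\e}$, and Theorem \ref{thm:BB} applies to $\MM_\e-\EE^{\Xi_\e}_{v,\e}$.

\begin{lem}\label{lem:Small}
Fix $R>0$. As $\e\to0$, the total variation of $\MA^{\Xi_\e}_{v,\e}(u)$ and the number $\EE^{\Xi_\e}_{v,\e}(u)$ tend to $0$, uniformly over $\theta_\e$-psh functions with $|u|\leq R$.
\end{lem}
\begin{proof}
It suffices to prove the first claim for smooth $u$. We have $\Xi_\e=-\sum a_i\sigma_i$, where $\sigma_i:=\Theta_i+\ddc\log(|s_i|^2+\e)$. With $b_i:=\e/(|s_i|^2+\e)$, a direct computation gives $\sigma_i\geq b_i\Theta_i$ and $m_{\sigma_i}=b_im_{\Theta_i}$. Hence
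$$
\int|\MA^{\sigma_i}_{v,\e}(u)|\leq C\,H_i\cdot\{\theta_\e\}^{n-1}+C\int b_i\,(\om_Y+\theta_{\e,u})^n .
$$
The first term tends to $C\,H_i\cdot\alpha^{n-1}=0$. For the second, $b_i\leq\sqrt\e+C|\psi|/|\log\e|$, and $\int|\psi|(\om_Y+\theta_{\e,u})^n\leq C(R)$ by the Chern-Levine-Nirenberg inequality.
\end{proof}

\begin{lem}\label{lem:Limit}
Let $u_\e$ be uniformly bounded $\theta_\e$-psh functions with $\Ent_\e(u_\e)\leq C$, converging in $L^1$ to $u$ along a sequence $\e\to0$. Then $\EE_{g,\e}(u_\e)\to\EE_g(u)$, and $\EE^\eta_{g,\e}(u_\e)\to\EE^\eta_g(u)$ for every equivariant form $\eta$ on $X$. Moreover $\MA_{g,\e}(u_\e)\to\MA_g(u)$ weakly on $X$, and $\Ent(u)\leq\liminf\Ent_\e(u_\e)$.
\end{lem}
\begin{proof}
The entropy bound makes the densities $\theta_{\e,u_\e}^n/dV$ uniformly integrable, so $\int|u_\e-u|\theta^n_{\e,u_\e}\to0$. Uniformly bounded $\theta_1$-psh functions that converge in $L^1$ also converge in $L^1$ of any non-pluripolar measure. Since $\theta_{\e,u}^n\leq\theta_{1,u}^n$, we get $\int|u_\e-u|\theta_{\e,u}^n\to0$. Thus $d_{1,\e}(u_\e,u)\to0$. The energies of the bounded function $u$ for $\theta_\e$ and for $\om$ differ by $O(\e)$, so \eqref{eqn:Holder} gives the convergence of the energies. The identity $\EE_g^{\ddc f}(u)=\int f(\MA_g(u)-\MA_g(0))$ gives that of the measures. Finally, relative entropy is jointly lower semicontinuous for weak convergence.
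\end{proof}

We call $u\in\cE$ a \emph{Calabi-Yau potential} if $\om_u^n$ is a smooth positive volume form on $Y$. Such a function is bounded, smooth on $Y\setminus H$, and satisfies $\om_u\leq Ce^{-C\psi}\om_Y$ (\cite{EGZ09}, \cite[App.~B]{BBEGZ19}).

\begin{lem}\label{lem:Recovery}
\begin{itemize}
\item[i)] A Calabi-Yau potential $u$ is the $L^1$-limit of uniformly bounded smooth K\"ahler potentials $u_\e$ for $\theta_\e$ such that $\Ent_\e(u_\e)\to\Ent(u)$.
\item[ii)] Every $u\in\cE$ of finite entropy is the $d_1$-limit of Calabi-Yau potentials $u_j$ such that $\Ent(u_j)\to\Ent(u)$.
\end{itemize}
\end{lem}
\begin{proof}
For $(i)$, solve $\theta_{\e,u_\e}^n=c_\e\om_u^n$ with $\sup u_\e=\sup u$. The solutions are uniformly bounded \cite{DP10}. They converge to $u$ by Lemma \ref{lem:Limit} and uniqueness for the Monge-Amp\`ere equation.

For $(ii)$, write $\om_u^n=f\mu$, so that $f\log f\in L^1(\mu)$. By truncating, mollifying and adding a small multiple of $dV$, choose smooth positive volume forms $f_j\mu$ of mass $V$ with $f_j\to f$ and $f_j\log f_j\to f\log f$ in $L^1(\mu)$. The solutions of $\om_{u_j}^n=f_j\mu$, $\sup u_j=\sup u$, converge to $u$ by Proposition \ref{prop:E1}$(iv)$ and uniqueness.

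In both cases the gradients of the potentials converge in $L^1$, so the moment maps converge boundedly in measure. Hence the densities of the weighted measures converge in $L^1$, necessarily to that of $\MA_v(u)$. The entropy integrands are uniformly integrable, so the entropies converge.
\end{proof}

The next statement is known for polarized varieties \cite[Prop.~2.11]{HL25}; see also \cite{PTT23}.

\begin{prop}\label{prop:Convex}
$\MM$ is convex along psh geodesics in $\cE$.
\end{prop}
\begin{proof}
We show that $\MM(u_t)\leq(1-t)\MM(u_0)+t\MM(u_1)$. By Lemma \ref{lem:Recovery}$(ii)$ and lower semicontinuity, we may assume that $u_0,u_1$ are Calabi-Yau potentials. Approximate them as in Lemma \ref{lem:Recovery}$(i)$, and join the approximations by geodesics $u_{t,\e}$. These are uniformly bounded and uniformly Lipschitz in $t$. Theorem \ref{thm:BB} and Lemmas \ref{lem:Small}, \ref{lem:Limit} give
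$$
\MM_\e(u_{t,\e})\leq(1-t)\MM(u_0)+t\MM(u_1)+o(1).
$$
In particular the entropies are bounded. A subsequence converges in $L^1$, for every $t$, to a psh path from $u_0$ to $u_1$. By Lemma \ref{lem:Limit}, $\EE$ is affine along this path, which is therefore the geodesic, and the inequality passes to the limit.
\end{proof}

\subsection{A ray realizing the threshold}

\begin{prop}\label{prop:Ray}
Assume that $\Fut=0$ and $\sigma:=\sigma(X,\alpha)<\infty$. Let $\f\in\cE$ be bounded and of finite entropy. Then there is a geodesic ray $u_t\leq\f$ issuing from $\f$ such that
$$
\MM(u_t)\leq\MM(\f)+\sigma t,\qquad\JJ_T(u_t)=t+O(1),\qquad d_1(u_t,\f)=Vt,\qquad\Ent(u_t)\leq C(1+t).
$$
\end{prop}
\begin{proof}
By \eqref{eqn:Holder} and invariance, $\MM\geq-C(1+\JJ_T)$, so $\sigma$ is finite. Choose $u^j\in\cE$ with $\MM(u^j)\leq(\sigma+1/j)\JJ_T(u^j)-j$. Then $\JJ_T(u^j)\to\infty$. We may assume that $\JJ(u^j)\leq\JJ_T(u^j)+1$ and $\sup(u^j-\f)=0$. Then $t_j:=V^{-1}(\EE(\f)-\EE(u^j))$ equals $\JJ_T(u^j)+O(1)$.

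Let $(u^j_t)_{0\leq t\leq t_j}$ be the geodesic from $\f$ to $u^j$. It has speed $V$ and satisfies $u^j\leq u^j_t\leq\f$. Therefore $\JJ(u^j_t)\leq t+C$ and, for every $\xi$,
$$
\JJ(\xi\cdot u^j_t)\geq\JJ(\xi\cdot u^j)-(t_j-t)\geq t-C .
$$
For large $j$, Proposition \ref{prop:Convex} gives $\MM(u^j_t)\leq\MM(\f)+(\sigma+1/j)t$, and hence $\Ent(u^j_t)\leq C(1+t)$. By Proposition \ref{prop:E1}$(iv)$ and Ascoli's Theorem, a subsequence converges to a ray with the required properties.
\end{proof}

\section{Special Approximations over a singular base}\label{sec:4}

\begin{thm}\label{thm:Special}
Let $\cY$ be an snc model, $D\geq\cY_0$ a vertical $\Q$-divisor, and $\delta>0$. There is a K\"ahler test configuration $(\cX,\cA+\cD)$ for $(X,\alpha)$ such that, on an snc model $\cY'$ dominating $\cY$ and $\cX$,
$$
\cD\leq D,\qquad(\cA+\cD)^n\cdot(D-\cD)<\delta,\qquad(\cA+\cD)^n\cdot(\cK_{\cY'}-\cK_\cY)<\delta .
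$$
\end{thm}

We need a variant of the discrepancy bound \cite[Prop.~3.1]{Tru26a}. The use of Jacobians also comes from that paper.

\begin{lem}\label{lem:Jacobian}
Let $\cZ\to\cY$ be the normalized blow-up of a coherent ideal $\cI$, and let $\phi$ have singularities of type $(\cI,1)$. If $\Sigma\subset\cZ$ is a prime divisor with $d:=\ord_\Sigma\cI>0$, then for every $\e\in(0,1)$,
$$
1+\ord_\Sigma K_{\cZ/\cY}\leq(n+1)\big(d-\ord_\Sigma\cJ((1-\e)\phi)\big).
$$
\end{lem}
\begin{proof}
Work at a general point $z\in\Sigma$. Choose coordinates $x_0,\dots,x_n$ and generators $f_0,\dots,f_r$ of $\cI$ near the image of $z$, such that $f_0$ generates $\cI\cdot\cO_\cZ$ at $z$. Locally over $\cY$, the map $\cZ\to\cY\times\P^r$ is finite. So $n$ of the functions $x_j$ and $f_j/f_0$ are coordinates on $\Sigma$ at $z$. After adding the $x_jf_0$ to the generators, we may assume that these are $f_1/f_0,\dots,f_n/f_0$. Then
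$$
\det(\partial f_i/\partial x_j)\,dx_0\wedge\dots\wedge dx_n=f_0^n\,df_0\wedge d(f_1/f_0)\wedge\dots\wedge d(f_n/f_0)
$$
vanishes along $\Sigma$ to order exactly $(n+1)d-1$. For $f\in\cI$ the function $|df|^2|f|^{2\e-2}$ is locally integrable, being a multiple of the Laplacian of the psh function $|f|^{2\e}$. Hence each $\partial f_i/\partial x_j$ lies in $\cJ((1-\e)\phi)$, and the inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Special}]
Let $q:\cY\to X\times\P^1$ be the natural map, $B$ a $q$-very ample line bundle, and $\kappa$ a K\"ahler form on $\cY$. Let $\gamma$ be the sum of $\om$ and a curvature form of $D$. Its class $\cA+D$ is big, since $\cA+\cY_0$ is the pullback of a K\"ahler class. Take $C_0,s_0,\fb$ as in Proposition \ref{prop:Big}. Away from $\cY_0$, each $\widetilde H_i$ is covered by positive dimensional compact subvarieties on which this class is trivial. Therefore $\widetilde H_i\subset\mathrm E_{\mathrm{nK}}(\gamma)$, that is,
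\begin{equation}\label{eqn:Horizontal}
\fb\subset\cO_\cY(-\widetilde H_i).
\end{equation}
Fix $C_1\geq2C_0$ such that $C_1\kappa-K_\cY-jB$ is a K\"ahler class for $1\leq j\leq n+1$. Below, $m$ is large and divisible, and the constants $C$ do not depend on $m$.

\textbf{Step 1: The truncated ideals.}
Let $V_m$ be a $(m\gamma-C_1\kappa)$-psh function with minimal singularities, and set
$$
\cI_m:=\cJ(V_m)+\cO_\cY(-mD).
$$
This ideal is cosupported on $\cY_0$. It is invariant, because $\cJ(V_m)$ depends only on a cohomology class and $T\times\C^*$ is connected. By Proposition \ref{prop:Big}$(i)$ there is an $m\gamma$-psh function of type $(\cJ(V_m),1)$. Its maximum $\phi_m$ with $\log|s_{mD}|^2$ is $m\gamma$-psh, of type $(\cI_m,1)$, and less singular than $V_m$.

Apply Proposition \ref{prop:Big}$(i)$ again, to $(1-\e)\phi_m$ with $\e\ll1/m$. We obtain an $(m\gamma+C_1\kappa)$-psh function of type $(\cJ((1-\e)\phi_m),1)$. With $s:=C_1/m\leq s_0$, every prime divisor $\Sigma$ over $\cY$ thus satisfies
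$$
\ord_\Sigma\cI_m\leq m\,\nu_\Sigma(\gamma-s\kappa),\qquad\ord_\Sigma\cJ((1-\e)\phi_m)\geq m\,\nu_\Sigma(\gamma+s\kappa).
$$
Since $\nu_\Sigma$ is convex and non-negative,
$$
\nu_\Sigma(\gamma-s\kappa)-\nu_\Sigma(\gamma+s\kappa)\leq\frac{2s}{s_0+s}\,\nu_\Sigma(\gamma-s_0\kappa).
$$
Also $\nu_\Sigma(\gamma-s\kappa)\leq\nu_\Sigma(\gamma-s_0\kappa)\leq C\ord_\Sigma\fb$. We conclude that
\begin{equation}\label{eqn:Orders}
m^{-1}\ord_\Sigma\cI_m\leq C\ord_\Sigma\fb,\qquad\ord_\Sigma\cI_m-\ord_\Sigma\cJ((1-\e)\phi_m)\leq C\ord_\Sigma\fb .
\end{equation}

\textbf{Step 2: Descent to $X$.}
Let $W\subset X\times\P^1$ be a Stein open set on which $\om$ has a potential. The manifold $q^{-1}(W)$ is K\"ahler and weakly pseudoconvex. On it, for $1\leq j\leq n+1$, the line bundle $mD-K_\cY-jB$ has a metric with the singularities of $V_m$ and strictly positive curvature. Nadel's Vanishing Theorem \cite[Thm.~5.11]{Dem12} gives $R^jq_*(\cO(mD-jB)\otimes\cJ(V_m))=0$ for all $j\geq1$. By relative Castelnuovo-Mumford regularity \cite[Ex.~1.8.24]{Laz04}, $\cO(mD)\otimes\cJ(V_m)$ is $q$-generated. The same then holds for its sum with $\cO_\cY$, which is $\cO(mD)\otimes\cI_m$.

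The sheaf $\mathfrak a_m:=q_*(\cO(mD)\otimes\cI_m)$ is an invariant fractional ideal. It is trivial away from $X\times\{0\}$ because $X$ is normal. Let $\cX_m$ be its normalized blow-up, and write $\mathfrak a_m\cdot\cO_{\cX_m}=\cO(m\cD_m)$. The vertical divisor $\cD_m$ is ample over $X\times\P^1$. On an snc model $\cY'$ dominating $\cY$ and $\cX_m$, relative generation says that
$$
\cI_m\cdot\cO_{\cY'}=\cO_{\cY'}(-m(D-\cD_m)).
$$
Hence $\cD_m\leq D$, and $\beta_m:=\cA+\cD_m$ contains the positive current $\gamma+m^{-1}\ddc\phi_m-[D-\cD_m]$, which has bounded potentials. So $\beta_m$ is nef on $\cY'$. A class on a normal compact K\"ahler space is nef if its pullback to a resolution is \cite[Sec.~2]{DHP24}, so $\beta_m$ is nef on $\cX_m$. Since $\phi_m$ is less singular than $V_m$, monotonicity of non-pluripolar masses \cite[Thm.~1.16]{BEGZ10} gives $\Vol(\gamma-s\kappa)\leq\beta_m^{n+1}\leq\Vol(\gamma)$. Thus $\beta_m^{n+1}\to\Vol(\gamma)$.

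\textbf{Step 3: The intersection numbers.}
The class $\beta_m$ is pulled back from the normalized blow-up $\cZ_m$ of $\cI_m$. So $\beta_m^n\cdot\Sigma=0$ for the components $\Sigma$ of $\cY'_0$ that are contracted on $\cZ_m$. Let $\Sigma$ be any other component. If $\ord_\Sigma\cI_m=0$, then $\Sigma$ comes from a component of $\cY_0$, and its coefficients in $D-\cD_m$ and $\cK_{\cY'}-\cK_\cY$ vanish. Otherwise both coefficients are at most $C\ord_\Sigma\fb$, by \eqref{eqn:Difference}, Lemma \ref{lem:Jacobian}, \eqref{eqn:Horizontal} and \eqref{eqn:Orders}. Since $\beta_m$ is nef, Proposition \ref{prop:Big}$(iii)$ yields
$$
\beta_m^n\cdot(D-\cD_m)+\beta_m^n\cdot(\cK_{\cY'}-\cK_\cY)\leq C\sum_\Sigma(\ord_\Sigma\fb)\,\beta_m^n\cdot\Sigma\longrightarrow0 .
$$
Fix $m$ so that the left-hand side is less than $\delta$. For small rational $\e>0$, the divisor $\cD':=\e\cD_m+\frac12\cX_{m,0}$ satisfies $\cD'\leq D$, and $\cA+\cD'$ is K\"ahler on $\cX_m$. Take $\cX:=\cX_m$ and $\cD:=(1-r)\cD_m+r\cD'$, with $r>0$ small and rational.
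\end{proof}

\section{Equality of the thresholds}\label{sec:5}

\subsection{Slopes}
Let $z_\Sigma$ be local equations for the components of the central fibre of an snc model $\cY$, and $d\lambda$ a smooth volume form on $\cY$. By the definition of $\cK_\cY$, near $\cY_0$ we have
\begin{equation}\label{eqn:Local}
e^{g_{\cK_\cY}}\,\mu\wedge dt\wedge d^ct\ \asymp\ e^{-\sum a_ig_{\widetilde H_i}}\prod_\Sigma|z_\Sigma|^{-2}\,d\lambda .
\end{equation}

\begin{lem}\label{lem:Slopes}
Let $(\f_t)$ be the ray of a K\"ahler test configuration dominated by $\cY$. As $t\to\infty$:
\begin{itemize}
\item[i)] $t^{-1}\int g_D\MA_v(\f_t)\to(\Om^n\cdot D)_v$ for every vertical divisor $D$ on $\cY$;
\item[ii)] $t^{-1}\RR(\f_t)\to\RR^\NA$ and $t^{-1}\JJ_T(\f_t)\to\JJ_T^\NA$;
\item[iii)] $\limsup t^{-1}\Ent(\f_t)\leq\Ent^\NA$.
\end{itemize}
\end{lem}
\begin{proof}
$(i)$ The measures $\MA_v(\f_t)=v(m_\Om)\Om^n\wedge[\cY_\tau]$ converge weakly to $v(m_\Om)\Om^n\wedge[\cY_0]$, which does not charge the singular locus of $\cY_{0,\red}$. The function $g_D/t$ is bounded near $\cY_0$. Away from that locus it extends continuously to each component $\Sigma$, with value $\ord_\Sigma D/\ord_\Sigma\cY_0$.

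$(ii)$ For $\RR$, integrate \eqref{eqn:Fibre} over $\P^1\setminus\{0\}$. Clearly $\limsup t^{-1}\JJ_T(\f_t)\leq\JJ^\NA_T$. Conversely, write $\JJ_T(\f_t)=\JJ(t\xi_t\cdot\f_t)$ with $\xi_t$ bounded. Along a sequence on which $\xi_t\to\xi$, we get $t^{-1}\JJ_T(\f_t)\geq t^{-1}\JJ(t\xi\cdot\f_t)-C|\xi_t-\xi|\to\JJ^\NA_\xi$.

$(iii)$ Choose $g_{\widetilde H_i}\geq0$. Since $\Om^n\wedge dt\wedge d^ct\leq C\prod|z_\Sigma|^{-2}d\lambda$, \eqref{eqn:Local} gives
$$
\Ent(\f_t)\leq C+\int g_{\cK_\cY}\MA_v(\f_t)+C\sum_ie_i(t),\qquad e_i(t):=\int g_{\widetilde H_i}\,\om_{\f_t}^n .
$$
On $\P^1$, the current $\ddc e_i$ is the direct image of $(\widetilde\Theta_i-[\widetilde H_i])\wedge\Om^n$, where $\widetilde\Theta_i$ is smooth. As $\widetilde H_i$ is horizontal, this is a finite measure with no atom at $0$. Hence $e_i(t)=o(t)$, and $(i)$ finishes the proof.
\end{proof}

\subsection{Approximation of rays}

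\begin{prop}\label{prop:Approx}
Let $(u_t)_{t>0}$ be a psh ray in $\cE$, bounded above, with $\Ent(u_t)=O(t)$ as $t\to\infty$. There is $C>0$ with the following property. For every integer $k\geq1$ there are a K\"ahler test configuration with ray $(\f_t)$ and a number $c$ such that, for an unbounded set of $t$,
$$
d_1(\f_t-ct,u_t)\leq\frac{Ct}{k},\qquad\Ent^\NA\leq\frac{\Ent(u_t)}{t}+\frac Ck .
$$
\end{prop}
\begin{proof}
The constants $C$ are independent of $k$, whereas the terms $O(1)$ may depend on $k$. We always take $t$ large in terms of $k$.

\textbf{Step 1: The test configuration.}
The ray extends to an $\om$-psh function $U$ on $Y\times\{|\tau|<1\}$. Its Lelong numbers vanish for $\tau\neq0$, by Proposition \ref{prop:E1}$(iv)$. So $\cJ(k^2U)$ is an invariant ideal cosupported on $Y\times\{0\}$. Choose an snc model $\cY$ on which it becomes $\cO(-G)$, and put
$$
g:=-k^{-2}g_G,\qquad a:=g_{\cK_\cY},\qquad f:=g+k^{-1}a .
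$$
By the Ohsawa-Takegoshi Theorem and because $\cK_\cY\geq0$,
\begin{equation}\label{eqn:Below}
u_t\leq g_t+O(1)\leq f_t+O(1).
\end{equation}
Choose an integer $c$ such that $D:=k^{-1}\cK_\cY-k^{-2}G+c\cY_0\geq\cY_0$, and apply Theorem \ref{thm:Special} with $\delta=k^{-2}$. Write $\f'_t:=\f_t-ct$, $\nu_t':=\MA_v(\f_t)$ and $\nu_t:=\MA_v(u_t)$. Near the central fibre, $f-\f'$ is a Green function of $D-\cD$. The divisors $D-\cD$ and $\cK_{\cY'}-\cK_\cY$ are effective and $v$ is bounded on the moment polytope, so Lemma \ref{lem:Slopes}$(i)$ gives
\begin{equation}\label{eqn:Contact}
\f'_t\leq f_t+O(1),\qquad\int|f_t-\f'_t|\,\nu'_t\leq\frac{Ct}{k^2},\qquad\Ent^\NA\leq\frac1t\int a_t\,\nu'_t+\frac{C}{k^2}.
\end{equation}

\textbf{Step 2: Two integrability properties.}
By \eqref{eqn:Local} together with $a_i>-1$, and by the definition of the multiplier ideal,
$$
\int_1^\infty e^{-t/k}\Big(\int e^{a_t}\mu\Big)dt<\infty,\qquad\int_1^\infty e^{-t}\Big(\int e^{k^2(g_t-u_t)}dV\Big)dt<\infty .
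$$
We restrict to the unbounded set of $t$ where both integrands are at most $1$. If $\mu/dV\in L^p$ and $p'$ is the conjugate exponent, H\"older's inequality gives $\int e^{k^2(g_t-u_t)/p'}\mu\leq Ce^t$. By \eqref{eqn:Jensen},
$$
\int a_t\,\nu_t\leq\Ent(u_t)+\frac tk,\qquad\int(g_t-u_t)\,\nu_t\leq\frac{Ct}{k^2}.
$$
Set $h:=\f'_t-u_t$. By \eqref{eqn:Below} and \eqref{eqn:Contact}, its positive and negative parts satisfy $h_+\leq f_t-u_t+O(1)$ and $h_-\leq|f_t-\f_t'|+O(1)$. Therefore
\begin{equation}\label{eqn:Parts}
\int h_+\,\nu_t\leq\frac{\Ent(u_t)}{k}+\frac{Ct}{k^2},\qquad\int h_-\,\nu_t'\leq\frac{Ct}{k^2}.
\end{equation}

\textbf{Step 3: Conclusion.}
By \eqref{eqn:Concave}, $\int h\,\nu_t'\leq\int h\,\nu_t$. It follows that
$$
\int|h|\,(\nu_t+\nu_t')\leq2\int h_+\,\nu_t+2\int h_-\,\nu'_t\leq\frac{Ct}k,
$$
which bounds $d_1$. Moreover $k^{-1}a_t=f_t-g_t\leq(f_t-\f'_t)+h+O(1)$. So \eqref{eqn:Contact} and \eqref{eqn:Parts} give
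$$
\frac1k\int a_t\,\nu'_t\leq\int h\,\nu_t+\frac{Ct}{k^2}\leq\frac{\Ent(u_t)}k+\frac{Ct}{k^2}.
$$
The last inequality in \eqref{eqn:Contact} now yields the bound on $\Ent^\NA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
If $\MM\geq\sigma\JJ_T-C$, then $\MM^\NA\geq\sigma\JJ_T^\NA$ by Lemma \ref{lem:Slopes}. Hence $\sigma(X,\alpha)\leq\sigma^\NA(X,\alpha)$.

For the converse we may assume that $\sigma(X,\alpha)<\infty$. Apply Proposition \ref{prop:Approx} to the ray of Proposition \ref{prop:Ray} issuing from $0$. The functionals $\RR$ and $\JJ_T$ are translation invariant and satisfy \eqref{eqn:Holder}. Their values at $\f_t$ and at $u_t$ therefore differ by at most $Ctk^{-2^{-n}}$, for an unbounded set of $t$. Let $t\to\infty$ in this set and use Lemma \ref{lem:Slopes}$(ii)$. We obtain test configurations with
$$
\MM^\NA\leq\sigma(X,\alpha)+Ck^{-2^{-n}},\qquad|\JJ_T^\NA-1|\leq Ck^{-2^{-n}} .
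$$
Letting $k\to\infty$ gives $\sigma^\NA(X,\alpha)\leq\sigma(X,\alpha)$.
\end{proof}

\section{Minimizers of the Mabuchi functional}\label{sec:6}
Theorem \ref{thmC} is the combination of Propositions \ref{prop:Regularity}, \ref{prop:Minimize} and \ref{prop:Unique}.

\subsection{A priori estimates}

\begin{prop}\label{prop:Estimates}
Let $\Om=\theta_\e+\ddc u$ be a K\"ahler form on $Y$ with $\sup u=0$, and suppose that
\begin{equation}\label{eqn:System}
v(m_u)\,\Om^n=e^F\mu_\e,\qquad L_uF=\tr_\Om\eta+h(\cdot,m_u),\qquad\int Fe^F\mu_\e\leq\Lambda,
\end{equation}
where $\eta$ is a smooth form with $\pm\eta\leq\Lambda\theta_\e$ and $h\in C^\infty(Y\times\ft^\vee)$. Then $|u|+|F|\leq C$, $\Om\leq Ce^{-C\psi}\om_Y$, and $u$ is bounded in $C^\infty_{\mathrm{loc}}(Y\setminus H)$. The bounds depend on $\Lambda$ and on $C^\infty$ bounds for $(\log v,\eta,h)$, but not on $\e$. For fixed $\e$, $u$ and $F$ are bounded in $C^\infty(Y)$.
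\end{prop}
\begin{proof}
The last sentence follows from the same proof, with $\om_Y$ replaced by $\theta_\e$ and $\psi$ by $-1$. Write $L:=L_u$, $\nu:=e^F\mu_\e$, and $m_u=m=(m^a)$ in a basis $(\xi_a)$ of $\ft$. Let $\ell_a,\ell_{ab}$ be the derivatives of $\log v$ evaluated at $m$, so that $L=\Delta_\Om+\sum\ell_a\hat\xi_a$. Norms without an index refer to $\Om$, and the index $Y$ refers to $\om_Y$. The moment maps of all $\theta_\e$-psh functions are uniformly bounded, and $\hat\xi_af=\langle dm^a,df\rangle$.

\textbf{Step 1: Uniform bounds.}
We use the argument of \cite[Sec.~3.1]{Liu26}. Every smooth $\theta_\e$-psh function $q$ satisfies $L(q-u)\geq\tr_\Om\theta_{\e,q}-C$. In particular $L(\pm F-\Lambda u)\geq-C$. Solve
$$
\theta_{\e,q}^n=c^{-1}\big(\sqrt{1+F^2}-u\big)\Om^n,\qquad\sup q=0 .
$$
Here $1\leq c\leq C$, by the entropy bound, Jensen's inequality and Skoda's uniform integrability. For $\delta>0$, the arithmetic-geometric mean inequality gives
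$$
L\big(F-\Lambda u+\delta(q-u)\big)\geq C^{-1}\delta\big(\sqrt{1+F^2}-u\big)^{1/n}-C .
$$
So $F$ and $u$ are bounded at a maximum point of the function on the left, and it follows that $F\leq C_\delta-\delta q$ everywhere. For small $\delta$, the densities of $\Om^n$ and $\theta_{\e,q}^n$ are then bounded in $L^p$ for some $p>1$. By \cite{DP10}, $u$ and $q$ are bounded, and hence $F\leq C$. The normalized solution of $\theta_{\e,q'}^n=c'\mu_\e$ is bounded as well. At a maximum point of $-F-\Lambda u+q'-u$ we find $e^{-F/n}\leq C$. Hence $F\geq-C$.

\textbf{Step 2: Integral bounds for the trace.}
Put $\lambda:=\tr_{\om_Y}\Om$ and $\lambda':=\tr_\Om\om_Y$. Then $\lambda\lambda'\geq1$ and $|df|_Y^2\leq\lambda|df|^2$. Write $\mu_\e=e^{\psi^+-\psi^-}\om_Y^n$, where $\psi^\pm$ are smooth and satisfy $\ddc\psi^\pm\geq-C\om_Y$, $C\psi\leq\psi^\pm\leq C$ and $|\hat\xi_a\psi^\pm|\leq C$. Since $\ddc m^a=\mathcal L_{\hat\xi_a}\Om$, we have $\Delta_Ym^a=\hat\xi_a\lambda+O(\lambda)$, and thus
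\begin{equation}\label{eqn:Drift}
\Delta_Y\log v(m)=\sum\ell_a\hat\xi_a\lambda+O(\lambda+\lambda|dm|^2).
\end{equation}
The Aubin-Yau inequality reads $\Delta_\Om\log\lambda\geq\lambda^{-1}\Delta_Y\log(\Om^n/\om_Y^n)-C\lambda'$. As in P\u aun's estimate \cite[App.~B]{BBEGZ19}, positivity of $C\om_Y+\ddc\psi^-$ gives $\lambda^{-1}\Delta_Y\psi^-\leq\Delta_\Om\psi^-+C\lambda'$. Together with \eqref{eqn:Drift}, these yield
$$
L(\log\lambda+\psi^-)\geq\lambda^{-1}\Delta_YF-C(1+\lambda'+|dm|^2).
$$
Next, $Lm^a=\mathcal L_{\hat\xi_a}\nu/\nu=\langle dm^a,dF\rangle+O(1)$. Hence, on $Y\setminus H$,
$$
L|m|^2\geq|dm|^2-C(1+|dF|^2),\qquad L(F^2)\geq2|dF|^2-C(1+\lambda'),\qquad L(\psi-u)\geq\lambda'-C .
$$
So there is a bounded function $G:=A_1|m|^2+A_2F^2$ such that
$$
L(\log\lambda+\psi^-+G)\geq\lambda^{-1}\Delta_YF+|dm|^2+|dF|^2-C(1+\lambda').
$$
No sign condition on $(\ell_{ab})$ is used here. Given $p\geq1$, choose first $b\gg p$ and then $A\gg b$, and set
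$$
Q:=\log\lambda+\psi^-+G-(b+1)F+A(\psi-u).
$$
Then
\begin{equation}\label{eqn:Q}
LQ\geq\lambda^{-1}\Delta_YF+|dm|^2+|dF|^2+2\lambda'-C_p .
\end{equation}
We have $\lambda^{-1}e^{pQ}\nu=e^Z\om_Y^n$, where
$$
Z:=(p-1)Q+G+B,\qquad B:=-bF+A(\psi-u)+\psi^+ .
$$
The definition of $B$ gives $b\Delta_YF\geq-\Delta_YB-A\lambda-C$, with $C$ independent of $b$ and $A$. We may integrate by parts because $e^{A\psi}$ vanishes to high order along $H$. Using $\langle dB,dZ\rangle_Y\geq-\frac14|d(Z-B)|_Y^2$, we get
$$
\int\lambda^{-1}\Delta_YF\,e^{pQ}\nu\geq-\frac1b\int\Big(\frac14|(p-1)dQ+dG|^2+A+C\lambda'\Big)e^{pQ}\nu .
$$
Note that $|dG|^2\leq C(|dm|^2+|dF|^2)$. Insert this estimate and \eqref{eqn:Q} into $\int(LQ+p|dQ|^2)e^{pQ}\nu=0$. For $b$ large the gradient terms are absorbed, and
$$
\int(\lambda'-C_p)\,e^{pQ}\nu\leq0 .
$$
Since $\lambda\leq C\lambda'^{\,n-1}\Om^n/\om_Y^n$, we have $e^Q\leq C_p'\lambda'^{\,n-1}$. So $e^{Q}$ is bounded on $\{\lambda'\leq2C_p\}$, and therefore $\int e^{pQ}\nu$ is bounded. After increasing $C_p$, this gives
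\begin{equation}\label{eqn:Lp}
\int\lambda^pe^{C_p\psi}\,\om_Y^n\leq C_p .
\end{equation}

\textbf{Step 3: Pointwise bounds.}
Let $\Pi$ denote any expression $C((1+\lambda)e^{-\psi})^C$. Then $\lambda'$, $|dm|$ and $|\Ric(\mu_\e)|$ are at most $\Pi$. The $(2,0)$-Hessian of $m^a$ vanishes, and $\Ric(\Om)-\ddc\log v(m)=\Ric(\mu_\e)-\ddc F$. In a unitary frame for $\Om$, the Bochner formula therefore reads
$$
L|dF|^2=|F_{ij}|^2+|F_{i\bar j}|^2+2\langle dLF,dF\rangle+\big(\Ric(\mu_\e)_{i\bar j}-F_{i\bar j}\big)F_{\bar i}F_j-\sum\ell_{ab}(\hat\xi_aF)(\hat\xi_bF).
$$
After multiplication by $e^{F/2}$ the term $F_{i\bar j}F_{\bar i}F_j$ cancels, as in \cite{CC21}:
$$
e^{-F/2}L\big(e^{F/2}|dF|^2\big)\geq|F_{ij}+\tfrac12F_iF_j|^2+|F_{i\bar j}|^2-2|dLF||dF|-\Pi|dF|^2 .
$$
Let $\nabla$ be the connection of $\om_Y$. By \eqref{eqn:System}, $|dLF|\leq\Pi(1+|\nabla\Om|_Y)$. The Aubin-Yau computation and \eqref{eqn:Drift} give $L\lambda\geq\Delta_YF+\Pi^{-1}|\nabla\Om|_Y^2-\Pi$. Finally $|\Delta_YF|\leq\lambda|F_{i\bar j}|$. By the Cauchy-Schwarz inequality,
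$$
W:=1+\lambda+e^{F/2}|dF|^2\qquad\text{satisfies}\qquad LW\geq-\Pi W .
$$
For $x\notin H$ take a coordinate ball $\mathbb B$ centred at $x$, of radius $r\geq C^{-1}e^{C\psi(x)}$, on which $|\psi-\psi(x)|\leq C$. Let $\zeta:=1-|z|^2/r^2$ and $W_1:=\zeta^{16n}W^2$. The term $|dW|^2$ in $\Delta_\Om(W^2)$ absorbs the drift and the cross term, so
$$
\Delta_\Om W_1\geq-\Pi\zeta^{-2}W_1=-\Pi\,W_1^{1-1/(8n)}W^{1/(4n)} .
$$
The Alexandrov maximum principle \cite[Thm.~9.1]{GT} and H\"older's inequality give
$$
(\sup W_1)^{1/(8n)}\leq\|\Pi W^{1/(4n)}\|_{L^{2n}(\mathbb B)}\leq\|\Pi\|_{L^{4n}(\mathbb B)}\|W\|_{L^1(\mathbb B)}^{1/(4n)} .
$$
The right-hand side is at most $Ce^{-C\psi(x)}$, by \eqref{eqn:Lp} and because $\int|dF|^2\nu=-\int F\,LF\,\nu\leq C$. Hence $W\leq Ce^{-C\psi}$.

On compact subsets of $Y\setminus H$, the form $\Om$ is now uniformly equivalent to $\om_Y$, and $F$ and $m$ are uniformly Lipschitz. The $C^{2,\beta}$ estimate of \cite{Wan12} and the Schauder estimates for \eqref{eqn:System} bound all higher derivatives.
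\end{proof}

\subsection{Regularity of minimizers}

\begin{prop}\label{prop:Regularity}
Let $\f$ minimize $\MM$ on $\cE$, with $\sup\f=0$. Then $\om_\f$ is a singular $(v,w)$-cscK metric. The constant in Definition \ref{def:cscK}, and the bounds for $\f$ in $L^\infty(X)$ and $C^\infty_{\mathrm{loc}}(X_\reg)$, depend on $\f$ only through an upper bound for $\Ent(\f)$.
\end{prop}
\begin{proof}
Note that $\Fut=0$. Fix $f\in\cH$, a number $A\geq1$ with $\rho+A\om_f\geq0$, and $s_0\in(0,1)$. Set
$$
\II_f(u):=\EE_v(u)-\EE_v(f)-\int(u-f)\MA_v(u),\qquad\NN:=\Ent+A\,\II_f,\qquad\MM_s:=s\MM+(1-s)\NN .
$$
The derivative of $\II_f$ is $-L_u(u-f)\MA_v(u)$. Integrating it along the segment from $f$ to $u$ shows that $\II_f(u)$ is comparable to $\II(u,f)$, uniformly in $f$. It also shows that $\II_f-\EE_v^{\om_f}+\EE_{\tilde v}$ is constant, where $\tilde v(x):=nv(x)+\langle v'(x),x\rangle$.

On $Y$ put $\MM_{s,\e}:=s(\MM_\e+c_\e\EE_{v,\e})+(1-s)\NN_\e$, where $c_\e\to0$ is chosen to make this functional translation invariant. Its critical points are the solutions of
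\begin{equation}\label{eqn:Critical}
\MA_{v,\e}(u)=e^F\mu_\e,\qquad L_u\big(F-(1-s)A(u-f)\big)=s\big(\tr_{u,v}\rho-w(m_u)-c_\e\big).
\end{equation}
This system has the form \eqref{eqn:System}, with $\eta=s\rho-(1-s)A\theta_{\e,f}$.

\textbf{Step 1: Limits of critical points are minimizers.}
Let $u_\e$ be solutions of \eqref{eqn:Critical} with $\sup u_\e=0$, bounded entropy and parameters $s_\e\to s\in[0,s_0]$, along a sequence $\e\to0$. By Proposition \ref{prop:Estimates}, a subsequence converges boundedly and in $C^\infty_{\mathrm{loc}}(Y\setminus H)$ to some $u\in\cE$. The functions $F$ are uniformly bounded, so $\Ent_\e(u_\e)\to\Ent(u)$.

Let $u'$ be a Calabi-Yau potential, with approximations $u'_\e$ as in Lemma \ref{lem:Recovery}. Since $\eta+\Xi_\e\leq\Ric(\mu_\e)$, Theorem \ref{thm:BB} applies to $\MM_{s_\e,\e}-\EE_{v,\e}^{\Xi_\e}$, whose derivative at $u_\e$ is $-\MA^{\Xi_\e}_{v,\e}(u_\e)$. Lemma \ref{lem:Small} gives $\MM_{s_\e,\e}(u'_\e)\geq\MM_{s_\e,\e}(u_\e)-o(1)$. By Lemma \ref{lem:Limit}, $\MM_s(u')\geq\MM_s(u)$. So $u$ minimizes $\MM_s$, by Lemma \ref{lem:Recovery}$(ii)$. Comparing $u$ with $\f$ and using $\MM(u)\geq\MM(\f)$, we find
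\begin{equation}\label{eqn:Gap}
\Ent(u)\leq\NN(u)\leq\NN(\f).
\end{equation}

\textbf{Step 2: Existence of critical points.}
Let $\mathcal B$ be the Banach space of invariant $C^{3,1/2}$ functions on $Y$. For $G\in\mathcal B$, let $u=u(G)$ be the solution of $\theta_{\e,u}^n=ce^G\mu_\e$ with $\sup u=0$. By Yau's Theorem and Schauder theory, $G\mapsto u$ is continuous into $C^{5,1/2}$. On bounded sets it is bounded, with $\theta_{\e,u}$ uniformly positive. Let $\Psi\in C^{5,1/2}$ solve
$$
L_u\Psi=\tr_{u,v}\rho-w(m_u)-c_\e,\qquad\int\Psi\,dV=0,
$$
which is possible by the choice of $c_\e$. Define
$$
\Phi_s(G):=\begin{cases}s\Psi+(1-s)A(u-f)-\log v(m_u),&0\leq s\leq s_0,\\ (1+s)\big(A(u-f)-\log v(m_u)\big),&-1\leq s\leq0.\end{cases}
$$
The values lie in $C^{4,1/2}$, so this is a compact homotopy, and $\Phi_{-1}=0$. Its fixed points are smooth by bootstrapping. For $s\geq0$ they solve \eqref{eqn:Critical}. For $s\leq0$ they solve
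$$
v(m_u)^{1+s}\,\theta_{\e,u}^n=c\,e^{(1+s)A(u-f)}\mu_\e,
$$
which again has the form \eqref{eqn:System}, with weight $v^{1+s}$. In this case $c$ is bounded above by Jensen's inequality, so $\Ent_\e(u)\leq R_0$ with $R_0$ independent of $s$ and $\e$.

Fix $R>\max\{R_0,\NN(\f)\}$. By \eqref{eqn:Gap}, for small $\e$ no fixed point of any $\Phi_s$ has $\Ent_\e(u)=R$. Fix such an $\e$. By Proposition \ref{prop:Estimates}, the fixed points with $\Ent_\e(u)\leq R$ have norm less than some $R'$. So there are no fixed points on the boundary of the bounded open set $\{G:\Ent_\e(u(G))<R,\ \|G\|<R'\}$, which contains $0$. By the homotopy invariance of the Leray-Schauder degree, $\Phi_{s_0}$ has a fixed point in this set. By Step 1, these fixed points subconverge to a minimizer of $\MM_{s_0}$ as $\e\to0$.

\textbf{Step 3: Convergence to $\f$.}
Choose $f_j\in\cH$ converging to $\f$, then admissible constants $A_j\to\infty$. Then choose $s_j\to1$ so fast that $(1-s_j)A_j(1+\|f_j\|_{C^j(Y)})\to0$ and $(1-s_j)A_j\om_{f_j}\leq\om$. Let $u_j$ be the minimizer given by Step 2 for these data. By \eqref{eqn:Gap},
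$$
\II_{f_j}(u_j)\leq\II_{f_j}(\f)+C/A_j\longrightarrow0,
$$
so $u_j\to\f$ in $\cE$. Comparing $u_j$ with $\f$ also gives $\MM(u_j)\leq\MM(\f)+O((1-s_j)A_j)$. Hence $\Ent(u_j)\to\Ent(\f)$. For large $j$, the function $u_j$ is thus a limit of solutions of \eqref{eqn:Critical} with entropy at most $\Ent(\f)+1$ and uniformly bounded data. The bounds of Proposition \ref{prop:Estimates} pass to $u_j$ and then to $\f$, and \eqref{eqn:Critical} converges on $X_\reg$ to $S_v(\f)=w(m_\f)$.
\end{proof}

\subsection{Singular cscK metrics are minimizers}
Let $\chi_r:=\chi(\psi/r)$, where $\chi$ is a cut-off function equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,0]$. Then $\hat\xi\chi_r=O(1/r)$, and
\begin{equation}\label{eqn:Cutoff}
\pm\ddc\chi_r\leq C\gamma_r,\qquad d\chi_r\wedge d^c\chi_r\leq C\gamma_r,\qquad\text{where }\gamma_r:=\ddc e^{\psi/r}+Cr^{-1}\om_Y .
\end{equation}
The closed positive current $\gamma_r$ has mass $O(1/r)$. By the Chern-Levine-Nirenberg inequality, so does locally its product with fixed positive $(1,1)$-currents having bounded potentials.

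\begin{prop}\label{prop:Minimize}
If $\om_\f$ is a singular $(v,w)$-cscK metric, then $\f$ minimizes $\MM$ on $\cE$.
\end{prop}
\begin{proof}
Write $\nu:=\MA_v(\f)=e^F\mu$. The equation says that $L_\f F=\tr_{\f,v}\rho-w(m_\f)$, and this function is $\nu$-integrable. As $F$ is bounded, \eqref{eqn:Cutoff} gives $\int L_\f F\,\nu=\lim_r\int F\,L_\f\chi_r\,\nu=0$. Hence $\MM$ is translation invariant.

\textbf{Step 1: Compactly supported perturbations.}
Let $h\geq0$ be smooth with compact support in $X_\reg$, and such that $\om_{\f+h}>0$ on $X_\reg$. We claim that $\MM(\f+h)\geq\MM(\f)$.

Take $r$ such that $\chi_r=1$ near the support of $h$. For small $\delta>0$, the function $\f+\delta(1-\chi_r)(\psi-\f)$ is strictly $\om$-psh on $Y\setminus H$, and it equals $\delta\psi+O(1)$. Let $\f'$ be its regularized maximum with $\frac\delta2\psi-C$. For $C$ large, $\f'=\f$ near the support of $h$, while $\f'=\frac\delta2\psi-C$ near $H$. So $\om_{\f'}$ extends from $Y\setminus H$ to an equivariant K\"ahler form $\theta$ on $Y$, for which $h$ is a K\"ahler potential.

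Apply Theorem \ref{thm:BB} to the $(v,w)$-Mabuchi functional $K$ of $(Y,\theta)$ and the geodesic from $0$ to $h$. Here $0\leq\dot u_0\leq h$, and $K'(0)$ vanishes on the support of $h$. Thus $K(h)\geq K(0)$. Integrating the derivatives along segments gives $K(h)-K(0)=\MM(\f+h)-\MM(\f)$, which proves the claim.

\textbf{Step 2: Approximation.}
By Lemma \ref{lem:Recovery} and translation invariance, it suffices to prove that $\MM(u)\geq\MM(\f)$ for Calabi-Yau potentials $u\geq\f+2$. Let $\vartheta$ be smooth and convex, with $\vartheta(x)=0$ for $x\leq-1$ and $\vartheta(x)=x$ for $x\geq1$. For small $a>0$ set
$$
u_a:=(1-a)u+a\psi,\qquad\f_a:=\f+\vartheta(u_a-\f).
$$
The functions $\f_a$ are uniformly bounded, and strictly $\om$-psh on $X_\reg$. They equal $u_a$ on $K_a:=\{a\psi\geq-\frac12\}$, and $\f$ on $\{a\psi\leq-C\}$. By Step 1, $\MM(\f_a)\geq\MM(\f)$.

On $Y\setminus H$ we have $\om_{u_a}=(1-a)\om_u+a\om_Y$. Its volume is $(\alpha-a\sum c_iH_i)^n=V+O(a^2)$, because $\alpha^{n-1}\cdot H_i=0$. The set $Y\setminus K_a$ has exponentially small volume and shrinks to $H$. Therefore
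$$
\int_{Y\setminus K_a}\om_{\f_a}^n=V-\int_{K_a}\om_{u_a}^n\leq Ca^2+\int_{Y\setminus K_a}\big(\om_u^n+Ca(\om_u+\om_Y)^n\big)=o(a).
$$
The growth conditions on $\om_\f$ and $\om_u$, and the interior gradient estimate for the Laplacian, give $|d\f|_Y+|du|_Y\leq Ce^{-C\psi}$. It follows that $\log(\MA_v(\f_a)/\mu)\leq C\min\{|\psi|,1/a\}$. So $Y\setminus K_a$ contributes at most $o(1)$ to $\Ent(\f_a)$. On $K_a$ the entropy integrand converges pointwise to that of $u$, and it is bounded above by the integrable form $C|\psi|(\om_u+\om_Y)^n$. By Fatou's Lemma, $\limsup_{a\to0}\Ent(\f_a)\leq\Ent(u)$. By Proposition \ref{prop:E1}$(iv)$, $\f_a\to u$ in $\cE$. We conclude that $\MM(u)\geq\limsup\MM(\f_a)\geq\MM(\f)$.
\end{proof}

\subsection{Uniqueness}

\begin{prop}\label{prop:Unique}
If $T$ is maximal and $u_0,u_1$ minimize $\MM$, then $u_1=\xi\cdot u_0+c$ for some $\xi\in\ft$ and $c\in\R$.
\end{prop}
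\begin{proof}
\textbf{Step 1: The geodesic is smooth on $X_\reg$.}
By Proposition \ref{prop:Convex}, the geodesic $(u_t)$ consists of minimizers, and their entropies are bounded. So the estimates of Proposition \ref{prop:Regularity} are uniform in $t$. In particular $F_t:=\log(\MA_v(u_t)/\mu)$ is uniformly bounded. As the endpoints are bounded, $|u_t-u_{t'}|\leq C|t-t'|$.

The difference $u_t-u_{t'}$ solves a linear elliptic equation of fourth order, whose coefficients and ellipticity are locally uniformly controlled on $X_\reg$. Hence $t\mapsto u_t$ is Lipschitz with values in $C^k_{\mathrm{loc}}(X_\reg)$, for every $k$. Mollifying in $t$ shows that the geodesic equation holds in the form $\ddot u_t=|d\dot u_t|^2_{\om_{u_t}}$ in the sense of distributions. By bootstrapping, $u_t(x)$ is smooth on $X_\reg\times(0,1)$.

\textbf{Step 2: The velocity is a Killing potential.}
Let $\Om=\om+\ddc U$ be the form of the geodesic, and $\Gamma:=v(m_\Om)\Om^n$. Contracting $\Om^{n+1}=0$ with $\xi\in\ft$ gives $dm_\Om\wedge\Om^n=0$. So $\Gamma$ is closed, and $m_\Om$ is constant on the leaves of the Monge-Amp\`ere foliation. Let $Z_t$ be the $(1,0)$-gradient of $\dot u_t$. The formula of Bedford-Burns \cite{BeBu79} (see also \cite{BB17}) for the curvature of the fibrewise volume form along the leaves gives, up to a positive constant,
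$$
(\ddc F-\rho)\wedge\Gamma=|\bar\partial Z_t|^2\,\MA_v(u_t)\wedge dt\wedge d^ct .
$$
Multiply by $\zeta(t)\chi_r$, with $\zeta\geq0$ smooth and compactly supported in $(0,1)$, and move $\ddc$ onto this factor. The terms containing derivatives of $\chi_r$ tend to $0$ as $r\to\infty$, by \eqref{eqn:Cutoff}, the Cauchy-Schwarz inequality and the boundedness of $F$. By \eqref{eqn:Fibre}, $\EE_{vw}(u_t)$ is affine, and the limit of the left-hand side is
$$
\int\zeta''(t)\big(\Ent(u_t)-\EE_v^\rho(u_t)\big)dt=\int\zeta''(t)\,\MM(u_t)\,dt=0 .
$$
So $Z_t$ is holomorphic. The Hamiltonian vector field $\zeta_t$ of $\dot u_t$ is then a holomorphic Killing field on $X_\reg$ that commutes with $T$.

\textbf{Step 3: The Killing field lies in $\ft$.}
Holomorphic vector fields on $X_\reg$ extend to $X$ by normality, and they lift to $Y$. If $\beta$ is a holomorphic $1$-form on $Y$, then $\beta(Z_t)$ is constant, and $\beta(Z_t)\om_{u_t}^n$ is a multiple of $d(\dot u_t\,\beta\wedge\om_{u_t}^{n-1})$. Integrating against $\chi_r$ and using \eqref{eqn:Cutoff} gives $\beta(Z_t)=0$. So the flow of $\zeta_t$ lies in $\LAut(X)$.

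The Lie group of holomorphic isometries of $(X_\reg,\om_{u_t})$ acts properly and preserves a finite volume, so it is compact. In it, $T$ and the flow of $\zeta_t$ generate a subgroup whose closure is a torus $T'$. The vector fields of $T'$ extend, so $T'$ acts on $X$, and by continuity $T'\subset\LAut(X)$. Maximality gives $T'=T$. Thus $\dot u_t=m_{u_t}^{\xi_t}+c_t$, with $\xi_t\in\ft$ and $c_t\in\R$ smooth and bounded in $t$. Integrating in $t$ gives the result.
\end{proof}

\section{Proof of the Yau-Tian-Donaldson correspondence}\label{sec:7}

\begin{proof}[Proof of Theorem \ref{thmA}]
Conditions $(ii)$ and $(iii)$ both force $\Fut=0$, so they are equivalent by Theorem \ref{thmB}.

Assume $(ii)$. After acting by $T_\C$ and adding constants, a minimizing sequence for $\MM$ is bounded in $\cE$. It then has bounded entropy, and by Proposition \ref{prop:E1}$(iv)$ a subsequence converges to a minimizer. Proposition \ref{prop:Regularity} gives $(i)$.

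Assume $(i)$, and let $\om_\f$ be the metric. By Proposition \ref{prop:Minimize}, $\f$ minimizes $\MM$, so $\Fut=0$. If $\sigma(X,\alpha)\leq0$, the ray of Proposition \ref{prop:Ray} issuing from $\f$ consists of minimizers, and $\JJ_T$ is unbounded along it. But $\JJ_T$ is constant on the set of minimizers, by Proposition \ref{prop:Unique}. Hence $\sigma(X,\alpha)>0$, which is $(ii)$.
\end{proof}

\begin{rmk}
The maximality of $T$ is used only for $(i)\Rightarrow(ii)$. If the maximal torus is trivial, Theorems \ref{thmA} and \ref{thmC} say that $\alpha$ contains a singular cscK metric, necessarily unique, exactly when $(X,\alpha)$ is uniformly $K$-stable. When $X$ is smooth, resolving $\cX$ and perturbing $\cD$ shows that test configurations with smooth total space suffice, and we recover \cite[Thm.~A]{Tru26b}.
\end{rmk}

{\footnotesize
\begin{thebibliography}{BBEGZ19}
\bibitem[BeBu79]{BeBu79} E.~Bedford, D.~Burns, \emph{Holomorphic mapping of annuli in $\C^n$ and the associated extremal function}, Ann. Sc. Norm. Super. Pisa 6 (1979).
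\bibitem[BB17]{BB17} R.~Berman, B.~Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem[BBEGZ19]{BBEGZ19} R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem[BBJ21]{BBJ21} R.~Berman, S.~Boucksom, M.~Jonsson, \emph{A variational approach to the Yau-Tian-Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).
\bibitem[BDL20]{BDL20} R.~Berman, T.~Darvas, C.~H.~Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[Bou04]{Bou04} S.~Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004).
\bibitem[BEGZ10]{BEGZ10} S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).
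\bibitem[BHJ17]{BHJ17} S.~Boucksom, T.~Hisamoto, M.~Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).
\bibitem[BJ25]{BJ25} S.~Boucksom, M.~Jonsson, \emph{On the Yau-Tian-Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.
\bibitem[BJT26]{BJT26} S.~Boucksom, M.~Jonsson, A.~Trusiani, \emph{Weighted extremal K\"ahler metrics on resolutions of singularities}, arXiv:2412.06096.
\bibitem[CC21]{CC21} X.~Chen, J.~Cheng, \emph{On the constant scalar curvature K\"ahler metrics I, II}, J. Amer. Math. Soc. 34 (2021).
\bibitem[CCh24]{CCh24} Y.-W.~L.~Cho, Y.-J.~Choi, \emph{Continuity of solutions to complex Monge-Amp\`ere equations on compact K\"ahler spaces}, arXiv:2401.03935.
\bibitem[DaR17]{DaR17} T.~Darvas, Y.~Rubinstein, \emph{Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics}, J. Amer. Math. Soc. 30 (2017).
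\bibitem[DZ25]{DZ25} T.~Darvas, K.~Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, arXiv:2509.15173.
\bibitem[DHP24]{DHP24} O.~Das, C.~Hacon, M.~P\u aun, \emph{On the 4-dimensional minimal model program for K\"ahler varieties}, Adv. Math. 443 (2024).
\bibitem[Dem12]{Dem12} J.-P.~Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.
\bibitem[DP10]{DP10} J.-P.~Demailly, N.~Pali, \emph{Degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds}, Internat. J. Math. 21 (2010).
\bibitem[DR17]{DR17} R.~Dervan, J.~Ross, \emph{K-stability for K\"ahler manifolds}, Math. Res. Lett. 24 (2017).
\bibitem[EGZ09]{EGZ09} P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem[FHX26]{FHX26} Y.~Fang, J.~Han, M.~Xia, \emph{The envelope property for unibranch projective varieties (with an appendix on the singular Yau-Tian-Donaldson conjecture)}, arXiv:2611.26301.
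\bibitem[GT]{GT} D.~Gilbarg, N.~Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem[HL25]{HL25} J.~Han, Y.~Liu, \emph{$\mathbb G$-uniform weighted K-stability for models on klt varieties}, arXiv:2506.18039.
\bibitem[His16]{His16} T.~Hisamoto, \emph{Stability and coercivity for toric polarizations}, arXiv:1610.07998.
\bibitem[JP26]{JP26} S.~Jubert, C.-M.~Pan, \emph{Extremal Sasaki manifolds and weighted K-stability}, arXiv:2610.10216.
\bibitem[Lah19]{Lah19} A.~Lahdili, \emph{K\"ahler metrics with constant weighted scalar curvature and weighted K-stability}, Proc. Lond. Math. Soc. 119 (2019).
\bibitem[Lah23]{Lah23} A.~Lahdili, \emph{Convexity of the weighted Mabuchi functional and the uniqueness of weighted extremal metrics}, Math. Res. Lett. 30 (2023).
\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
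\bibitem[Li22]{Li22} C.~Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem[Liu26]{Liu26} Y.~Liu, \emph{Existence of singular cscK metrics on klt varieties}, arXiv:2611.40313.
\bibitem[MPWN25]{MPWN25} P.~Mesquita-Piccione, D.~Witt Nystr\"om, \emph{A transcendental non-Archimedean Calabi-Yau Theorem with applications to the cscK problem}, arXiv:2509.09442.
\bibitem[PT26]{PT26} C.-M.~Pan, T.~D.~T\^o, \emph{Weighted cscK metrics on K\"ahler varieties}, preprint.
\bibitem[PTT23]{PTT23} C.-M.~Pan, T.~D.~T\^o, A.~Trusiani, \emph{Singular cscK metrics on smoothable varieties}, preprint, 2023.
\bibitem[Sjo18]{Sjo18} Z.~Sj\"ostr\"om Dyrefelt, \emph{K-semistability of cscK manifolds with transcendental cohomology class}, J. Geom. Anal. 28 (2018).
\bibitem[Tos18]{Tos18} V.~Tosatti, \emph{Nakamaye's theorem on complex manifolds}, Proc. Sympos. Pure Math. 97.1 (2018).
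\bibitem[Tos26]{Tos26} V.~Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.
\bibitem[Tru26a]{Tru26a} A.~Trusiani, \emph{A solution to the Yau-Tian-Donaldson Conjecture through Special Fujita Approximations}, with an appendix by S.~Boucksom, arXiv:2605.30063.
\bibitem[Tru26b]{Tru26b} A.~Trusiani, \emph{On the transcendental Yau-Tian-Donaldson Conjecture}, arXiv:2609.31089.
\bibitem[Wan12]{Wan12} Y.~Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations}, Math. Res. Lett. 19 (2012).
\end{thebibliography}
}
\end{document}
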